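\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pf}{\mathrm{Pf}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\GG}{\mathbb G}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title{Threefolds with a Dense Set of Stably Rational Deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
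We construct smooth projective families of complex threefolds over a curve in which the stably rational fibres are dense, while the very general fibre is not stably rational. The fibres are conic bundles attached to two elliptic curves. They are stably rational when a Brauer class of order two vanishes on the associated Kummer surface. In suitable families the converse also holds, so the locus of stably rational fibres is determined exactly: it is a Hecke orbit. All fibres of a family have the same intermediate Jacobian.
\end{abstract}

\maketitle

\section*{Introduction}

Varieties are complex unless another ground field is named. For $\lambda\neq 0,1$ we put $f_\lambda(x)=x(x-1)(x-\lambda)$, and $E_\lambda$ is the elliptic curve $w^2=f_\lambda(x)$. The Kummer surface $w^2=f_\lambda(x)f_\mu(t)$ of $E_\lambda\times E_\mu$ carries the Brauer class
$$
\gamma\,=\,(x,\,t-1)\,+\,(x-1,\,t)~.
$$
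This class vanishes exactly when there is an isogeny $E_\mu\to E_\lambda$ which respects the labelling of the points of order two. We then say that $\lambda$ and $\mu$ are \emph{linked}. The values of $\mu$ linked to a given $\lambda$ form a countable dense subset of $\CC$.

We use $\gamma$ to study the locus of stably rational fibres in a smooth projective family over a connected base. This locus is a countable union of closed subsets (\cite{NS19}). For families of curves or surfaces it is either empty or the whole base. Hassett, Pirutka and Tschinkel (\cite{HPT18}) found families of fourfolds in which it is dense without being the whole base. Their rational fibres lie over Noether--Lefschetz loci.

The problem we consider is whether this can happen in the remaining dimension, three. Hassett, Kresch and Tschinkel (\cite{HKT23}) showed that stably rational threefolds of the kind found in \cite{BCSS85} can deform to threefolds which are not stably rational. For cubic threefolds, the very general one is not stably rational (\cite{EGS25}), those in a certain countable union of subvarieties of the moduli space have a decomposition of the diagonal (\cite{Voi17}), and Tschinkel and Zhang recently found stably rational ones. They point out that density might be expected, but does not follow from their constructions (\cite[\S 5]{TZ26}). To our knowledge, there was no family of complex threefolds with stably irrational very general fibre in which the stably rational fibres were known to be even Zariski dense.

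We show that such families exist. Let $b(y)$ be a monic polynomial of even degree $n\geq 2$ with distinct non-zero roots, and consider the threefold
\begin{equation}\label{eq:X}
X_{\lambda,\mu}:\qquad b(y)\,\big((x-\lambda)v^2-(x-\mu)\,y\,u^2\big)\,=\,x(x-1)
\end{equation}
in $\Aff^4$. For fixed $b$ and $\lambda$, these threefolds have smooth projective models which form a family over $\CC\setminus\{0,1,\lambda\}$. Our main result, Theorem \ref{thm:main}, states that $X_{\lambda,\mu}\times\PP^8$ is rational if $\lambda$ and $\mu$ are linked, and it gives a converse under a condition on the roots of $b$.

For $\lambda=-1$ and $b=(y-1)(y-3)$ we obtain a family defined over $\QQ$. Its stably rational fibres are dense in the Euclidean topology, and no fibre with transcendental $\mu$ is stably rational (Corollary \ref{cor:Q}). For a suitable quartic $b$ we decide the question for every fibre: it is stably rational if and only if $\mu$ is linked to $\lambda$ (Corollary \ref{cor:exact}). In contrast with \cite{HPT18}, these loci are not Hodge loci of the family, since the Hodge structure of the fibres does not vary at all (Proposition \ref{prop:family}).

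Both directions of the theorem come from the degree three class $(y)\cup\gamma$. In the linked case it vanishes on the fibre product of $X_{\lambda,\mu}$ and the rational threefold $X_{\lambda,\lambda}$ over the $y$-line. This produces rational points on certain torsors under tori, and the method of \cite{BCSS85}, \cite{CSS87}, \cite{TZ26} then shows that the two threefolds are stably birational. In the other case the same class is an unramified class on $X_{\lambda,\mu}\times E_\lambda$. Products with an elliptic curve were used to produce such classes in \cite{BO20} and \cite{CT19}. To see that ours is non-zero we degenerate to a conic with a rational point, following an idea of \cite{Sch19}.

\section{A Brauer class on Kummer surfaces}

\subsection{Symbols and conics}\label{sec:symbols}
Let $F$ be a field of characteristic different from two in which $-1$ is a square. We write $H^i(F)=H^i(F,\ZZ/2\ZZ)$, so $H^2(F)=\Br(F)_2$, and $(g_1,\ldots,g_i)$ is the cup product of the classes of $g_1,\ldots,g_i\in F^*$. We need the following facts.
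\begin{enumerate}
\item[(a)] Let $C$ be the conic of a quaternion algebra with class $\alpha\in H^2(F)$. The kernel of $H^i(F)\to H^i(F(C))$ is $\{0,\alpha\}$ for $i=2$ and it is $\alpha\cup H^1(F)$ for $i=3$ (\cite{Ara75}). If $h$ is a reduced norm of the algebra, then $\alpha\cup(h)=0$.
\item[(b)] If $(m_1,h_1)=(m_2,h_2)$, then there is an $h\in F^*$ such that this class is equal to both $(m_1,h)$ and $(m_2,h)$ (the common slot theorem, \cite[Ch.\ III]{Lam05}).
\item[(c)] If $F$ is the function field of a complex curve, then $H^i(F)=0$ for $i\geq 2$.
\end{enumerate}

\subsection{Linked Legendre curves}
Let $k$ be an algebraically closed field of characteristic different from two and let $\lambda,\mu\in k\setminus\{0,1\}$.

\begin{definition}
The elements $\lambda$ and $\mu$ are \emph{linked} if there is a homomorphism $\psi:E_\mu\to E_\lambda$ with $\psi(0,0)=(0,0)$ and $\psi(1,0)=(1,0)$.
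\end{definition}

Such a $\psi$ is an isogeny of odd degree and it maps $(\mu,0)$ to $(\lambda,0)$. Being linked is not affected by an algebraically closed extension of $k$.

A Brauer class of order two dies when a lift of it to $H^2(-,\ZZ/2\ZZ)$ becomes the class of a divisor (cf.\ \cite[\S 2]{GvG23} for $K3$ surfaces, and \cite{SZ12} for products of elliptic curves and their Kummer surfaces). For $\gamma$ this takes the following form.

\begin{proposition}\label{prop:gamma}
Let $\gamma=(x,t-1)+(x-1,t)\in H^2(k(x,t))$. The following are equivalent:
\begin{enumerate}
\item $\lambda$ and $\mu$ are linked,
\item $\gamma=(f_\lambda(x)f_\mu(t),\,h)$ for some $h\in k(x,t)^*$,
\item $\gamma$ vanishes over $k(E_\lambda\times E_\mu)=k\big(x,t,\sqrt{f_\lambda(x)},\sqrt{f_\mu(t)}\big)$.
\end{enumerate}
In particular, being linked is a symmetric relation.
\end{proposition}

\begin{proof}
We start with the identity
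\begin{equation}\label{eq:gamma}
\gamma\,=\,\big(f_\lambda(x)f_\lambda(t),\ t(t-1)(x-\lambda)(x-t)\big)~.
\end{equation}
Along the lines $x=0$, $x=1$, $t=0$, $t=1$ both sides have the residues $t-1$, $t$, $x-1$, $x$ respectively. Along $x=\lambda$, $t=\lambda$, $x=t$ and all other curves in $\Aff^2$ both sides are unramified. As $\Br(\Aff^2_k)_2=0$, they are equal.

Assume (1) and let $\phi\in k(t)$ be the map of projective lines induced by $\psi$. Over each of $0,1,\lambda,\infty$ lies exactly one branch point of $E_\mu\to\PP^1$, namely $0,1,\mu,\infty$ respectively. The ramification index of $\phi$ is odd at this point and even at the other points of the fibre. Hence $\phi/t$, $(\phi-1)/(t-1)$ and $(\phi-\lambda)/(t-\mu)$ are squares in $k(t)$. Substituting $\phi(t)$ for $t$ in (\ref{eq:gamma}) gives (2). Clearly (2) implies (3).

Assume (3). Let $P_0,P_1\in E_\lambda$ and $Q_0,Q_1\in E_\mu$ be the points $(0,0),(1,0)$. The square classes of $x$ and $x-1$ come from the elements $P_0$ and $P_1$ of $H^1(E_\lambda,\ZZ/2\ZZ)=E_\lambda[2]$, and similarly on $E_\mu$. Thus $\gamma$ is the image of
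$$
P_0\otimes Q_1+P_1\otimes Q_0\,\in\,H^2(E_\lambda\times E_\mu,\ZZ/2\ZZ)~.
$$
The Brauer group of a smooth variety injects into that of its function field, so by the Kummer sequence this element is the class of a line bundle. We have
$$
\Pic(E_\lambda\times E_\mu)\,=\,\Pic(E_\lambda)\oplus\Pic(E_\mu)\oplus\Hom(E_\mu,E_\lambda)~,
$$
and the Weil pairing identifies $E_\lambda[2]\otimes E_\mu[2]$ with $\Hom(E_\mu[2],E_\lambda[2])$. The K\"unneth component in this group of the class of a line bundle is the restriction to $E_\mu[2]$ of its component $\psi\in\Hom(E_\mu,E_\lambda)$. Our element maps $Q_0$ to $P_0$ and $Q_1$ to $P_1$, which gives (1).
\end{proof}

\begin{lemma}\label{lem:dense}
For $\lambda\in\CC\setminus\{0,1\}$, the set of all $\mu$ linked to $\lambda$ is countable and dense in $\CC$.
\end{lemma}

\begin{proof}
An isogeny class is countable. Write $\lambda=\lambda(\tau)$, where $\lambda(\cdot)$ is the modular lambda function. Let $\tau'=(l\tau+2m)/l'$, with $m\in\ZZ$ and $l,l'$ odd and positive. Multiplication by $l'$ is an isogeny $\CC/(\ZZ+\ZZ\tau')\to\CC/(\ZZ+\ZZ\tau)$ which maps $1/2$ to $1/2$ and $\tau'/2$ to $\tau/2$. So $\lambda(\tau')$ is linked to $\lambda(\tau)$. These $\tau'$ are dense in the upper half plane.
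\end{proof}

\section{Conic bundles with two Legendre parameters}

\subsection{The threefolds and their smooth models}
We fix
$$
b\,=\,(y-c_1)\cdots(y-c_n),\qquad a\,:=\,yb~,
$$
where $n\geq 2$ is even and the $c_j\in\CC^*$ are distinct. Let $\lambda,\mu\in\CC\setminus\{0,1\}$. Equation (\ref{eq:X}) defines a conic over $\CC(x,y)$. By \ref{sec:symbols}(c) we have $(a,b)=0$ and $(f_\lambda(x),f_\mu(x))=0$, so the class of this conic is
\begin{equation}\label{eq:alpha}
\alpha_{\lambda,\mu}(x)\,=\,\big(bf_\lambda(x),\,af_\mu(x)\big)\,=\,(a,f_\lambda(x))+(b,f_\mu(x))~.
\end{equation}

\begin{lemma}\label{lem:diag}
The threefold $X_{\lambda,\lambda}$ is rational.
\end{lemma}

\begin{proof}
Since $(y,b)=0$, the polynomial $b$ is a norm from $\CC(\sqrt y)$ to $\CC(y)$. It can thus be absorbed in the norm form $v^2-yu^2$. The resulting equation $(x-\lambda)(v^2-yu^2)=x(x-1)$ is linear in $y$.
\end{proof}

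\begin{proposition}\label{prop:family}
Fix $\lambda$ and let $U=\CC\setminus\{0,1,\lambda\}$. There is a smooth projective morphism $\cX\to U$ whose fibre $\cX_\mu$ is birational to $X_{\lambda,\mu}$ for every $\mu\in U$. The fibres are rationally connected and their Hodge structures are locally constant on $U$.
\end{proposition}

\begin{proof}
The conic is also defined by the diagonal form $\langle x-\lambda,\,-(x-\mu)y,\,-b\,x(x-1)\rangle$. On $\PP^1\times\PP^1$ we regard these coefficients as equations of the divisors
$$
\Delta_1=\{x=\lambda\},\quad \Delta_2=\{x=\mu\}\cup\{y=0,\infty\},\quad \Delta_3=\{x=0,1,\infty\}\cup\{b=0\}~.
$$
Their bidegrees $(1,0)$, $(1,2)$, $(3,n)$ are congruent modulo two. Blow up the two nodes of $\Delta_2$ and the $3n$ nodes of $\Delta_3$. The strict transforms of the $\Delta_i$ are smooth, they meet transversally without triple points, and their classes are still congruent modulo two. If $s_i$ are their equations, then $s_1z_1^2+s_2z_2^2+s_3z_3^2=0$ defines a conic bundle $\cX_\mu$ in the projectivization of a sum of three line bundles. It is smooth, because at each point the $s_i$ which vanish there have independent differentials. The blown up points form disjoint sections over $U$, so the construction can be carried out over $U$.

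A conic bundle over a rational surface is rationally connected, so only $H^3(\cX_\mu)$ can vary. By (\ref{eq:alpha}), the double covers of the components of the discriminant curve are as follows.
$$
\begin{array}{c|c|c|c|c|c}
\mbox{component}&x=0,1,\infty&x=\lambda&x=\mu&y=0,\infty&y=c_j\\ \hline
\mbox{square root of}&y&a&b&f_\lambda(x)&(x-\lambda)(x-\mu)
\end{array}
$$
They are all connected, so the conic bundle is standard, and its intermediate Jacobian is the Prym variety of the discriminant cover (\cite{Bea77}, \cite{Bel85}). It is therefore isogenous to the product of $E_\lambda^2$ and the Jacobians of $w^2=a(y)$ and $w^2=b(y)$. This product does not depend on $\mu$. Hence the period map has countable image, so it is constant.
\end{proof}

\subsection{The surfaces $S_{\lambda,\mu}$ and their points}\label{sec:S}
Let $K=\CC(y)$. Over $K$, equation (\ref{eq:X}) defines a surface with function field $\CC(X_{\lambda,\mu})$. We choose a smooth projective model $S=S_{\lambda,\mu}$ on which $x:S\to\PP^1_K$ is a relatively minimal conic bundle.

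If $\lambda\neq\mu$ we take the smooth cubic surface
\begin{equation}\label{eq:cubic}
b\,(x-\lambda z)v^2-a\,(x-\mu z)u^2\,=\,xz(x-z)~,
\end{equation}
fibred by the planes through the line $x=z=0$. It has five singular fibres, over $0,1,\infty,\lambda,\mu$, and the residues of $\alpha_{\lambda,\mu}$ at these points are $y,y,y,a,b$. If $\lambda=\mu$ then $S$ is a Ch\^atelet surface. It has four singular fibres, over $0,1,\infty,\lambda$, all with residue $y$.

The two components of a singular fibre are conjugate over the quadratic extension of $K$ defined by the residue. In particular $\dv(x)$ and $\dv(x-1)$ are norms of divisors defined over $K(\sqrt y)$, and therefore
$$
\beta_0\,:=\,(y,x),\qquad \beta_1\,:=\,(y,x-1)
$$
lie in $\Br(S)$. The class $(y,x)\in H^2(K(x))$ is ramified at $0$ but not at $1$, so it is neither $0$ nor $\alpha_{\lambda,\mu}$. By \ref{sec:symbols}(a),
\begin{equation}\label{eq:beta}
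\beta_0\,\neq\,0\quad\mbox{in }H^2(K(S))~.
\end{equation}
Let $S^\circ\subset S$ be the complement of the singular fibres.

We will use the following theorem of Colliot-Th\'el\`ene and Coray (\cite{CTC79}). On a smooth projective conic bundle over $\PP^1_F$, in characteristic zero, with at most five singular geometric fibres, every zero-cycle of degree one is rationally equivalent to an $F$-point. The passage from a degree three class to a zero-cycle in the next lemma is in the spirit of \cite{Blo81}.

\begin{lemma}\label{lem:point}
Let $F$ be an extension of $K$ in which $K$ is algebraically closed, and let $t\in F$ be an element with $t\neq0,1$ and $(y,t)\neq0$ in $H^2(F)$. Assume that
$$
(y,x,t-1)+(y,x-1,t)\,=\,0\quad\mbox{in }H^3(F(S))~.
$$
Then there is a point $m\in S^\circ(F)$ such that $x(m)/t$ and $(x(m)-1)/(t-1)$ are norms from $F(\sqrt y)$.
\end{lemma}

\begin{proof}
Put $\alpha=\alpha_{\lambda,\mu}$. By \ref{sec:symbols}(a) there is an $h\in F(x)^*$ with
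\begin{equation}\label{eq:h}
(y,x,t-1)+(y,x-1,t)\,=\,\alpha\cup(h)\quad\mbox{in }H^3(F(x))~.
\end{equation}
At each of the points $0,1,\infty,\lambda,\mu$, one of the reduced norms $bf_\lambda$, $af_\mu$ of the quaternion algebra $(bf_\lambda,af_\mu)$ has odd valuation. By weak approximation in this algebra there is a reduced norm with prescribed valuations at these points. Multiplying $h$ by it, we may assume that $h$ is a unit at all of them.

At any other closed point $P$ of $\PP^1_F$, the residue of (\ref{eq:h}) gives $\mathrm{ord}_P(h)\,\alpha(P)=0$. So the conic over $P$ has a rational point if $\mathrm{ord}_P(h)$ is odd, and it always has a zero-cycle of degree two. Hence there is a zero-cycle $\xi$ on $S_F^\circ$, of degree zero, whose push-forward to $\PP^1_F$ is $\dv(h)$.

The residues of (\ref{eq:h}) at $0,1,\infty$ give
$$
(y,h(0))=(y,t-1),\quad (y,h(1))=(y,t),\quad (y,h(\infty))=(y,t(t-1))~.
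$$
By the projection formula and Weil reciprocity,
$$
\beta_0(\xi)=\big(y,h(0)/h(\infty)\big)=(y,t),\qquad
\beta_1(\xi)=\big(y,h(1)/h(\infty)\big)=(y,t-1)~.
$$
Since $\Br(K)=0$, there is a point $o\in S(K)$, and the $\beta_i$ vanish at all $K$-points. The cycle $\xi+o$ is rationally equivalent to a point $m\in S(F)$. Then $\beta_0(m)=(y,t)$ and $\beta_1(m)=(y,t-1)$.

As $y,a,b$ are not squares in $F$, the only $F$-point of a singular fibre is its node, which is a $K$-point. Since $\beta_0(m)\neq0$, the point $m$ lies in $S^\circ$. Thus $(y,x(m))=(y,t)$ and $(y,x(m)-1)=(y,t-1)$, as required.
\end{proof}

\section{Rationality of torsors}

\subsection{Universal torsors over quartic del Pezzo surfaces}
For torsors under tori and their types we refer to \cite{CTS87}. The rationality of universal torsors over quartic del Pezzo surfaces is due to Tschinkel and Zhang (\cite{TZ26}). We include a proof of the form that we need. It uses a tangential projection (cf.\ \cite{CMR04}) and the Pfaffian equations of the torsor (cf.\ \cite{SS07}, \cite{SV10}).

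\begin{proposition}\label{prop:univ}
Let $Y$ be a smooth quartic del Pezzo surface over a field $F$ of characteristic zero. Let $\cT\to Y$ be a universal torsor with an $F$-point which does not lie over any of the sixteen lines. Then $\cT$ is $F$-rational.
\end{proposition}

\begin{proof}
Each line $\ell$ defines a function $g_\ell$ on $\cT_{\bar F}$, unique up to a scalar, namely the section of $\mathcal O(\ell)$. The span of these functions is Galois stable. Hence they define an $F$-morphism $\Phi:\cT\to W$ to a vector space of dimension $16$ over $F$.

Over $\bar F$, the surface $Y$ is the blow-up of $\PP^2$ in five points $p_i=(1,e_i,e_i^2)$ of a conic $q=0$. The sections of the pull-back of $\mathcal O(1)$ and those of the five exceptional curves give birational coordinates $\zeta\in\Aff^3$ and $y_1,\ldots,y_5$ on $\cT_{\bar F}$. The sixteen functions are
$$
g_i=y_i,\qquad g_{jk}=\frac{\det(\zeta,p_j,p_k)}{y_jy_k},\qquad g_0=\frac{q(\zeta)}{y_1\cdots y_5}~.
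$$
They determine $\zeta$ and the $y_i$, and the substitution $(\zeta,y_i)\mapsto(s^3\zeta,sy_i)$ multiplies all of them by $s$. So $\Phi$ is birational onto the cone over a sevenfold $Z\subset\PP(W)$. We will show that the image of the given $F$-point is a smooth point of $Z$, and that the projection $\rho:Z\dashrightarrow\PP^7$ from its embedded tangent space is birational. As $\rho$ is defined over $F$, this proves the proposition. We may now assume that $F=\bar F$.

\smallskip
\noindent\emph{Equations of $Z$.} For a skew $5\times5$ matrix $C$, let $\Pf(C)=(\Pf_i(C))\in F^5$ be the vector of its $4\times4$ Pfaffians, with signs such that $C\,\Pf(C)=0$. Let $C'$ be the skew matrix with entries
$$
C'_{jk}\,=\,(e_j+e_k)\,C_{jk}~.
$$
If $\Pf_5(C)=0$ and $C_{34}=0$, then $C_{13}C_{24}=C_{14}C_{23}$ and so
\begin{equation}\label{eq:pf}
\Pf_5(C')\,=\,\pm(e_1-e_2)(e_3-e_4)\,C_{13}C_{24}~.
\end{equation}
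For $w\in F^5$ define $C(w)$ by $C(w)_{jk}=w_jw_k(e_k-e_j)$. Then $C(w)'_{jk}=w_jw_k(e_k^2-e_j^2)$, so both $C(w)$ and $C(w)'$ have rank at most two.

The matrix $D(\zeta)=(\det(\zeta,p_j,p_k))$ has rank at most two. For $\zeta=(1,e,e^2)$ it is equal to $C(w)$ with $w_j=e_j-e$. Thus the quadratic form $\Pf_i(D(\zeta)')$ vanishes on the conic, and it is $\kappa_iq(\zeta)$ for a constant $\kappa_i$. Taking $\zeta$ general on the line $p_3p_4$ in (\ref{eq:pf}) shows that $\kappa_5\neq0$. Likewise all $\kappa_i$ are non-zero.

For the matrix $B=(g_{jk}/g_0)$ it follows that $\Pf(B)=0$ and $\Pf_i(B')=\kappa_ig_i/g_0$. The cone $G=\{B:\Pf(B)=0\}$ is irreducible of dimension seven. So, after rescaling the $g_i$, the part of $Z$ where $g_0\neq0$ is the graph
$$
\{(B,\Pf(B')):\ B\in G\}\,\subset\,\Aff^{15}~.
$$
The given point corresponds to a $B_0\in G$ with all off-diagonal entries non-zero, so it is a smooth point. Moreover the three-dimensional space $\ker B_0$ is not contained in a coordinate hyperplane.

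\smallskip
\noindent\emph{The projection.} Put $C=B-B_0$ and expand the quadratic maps $\Pf(B)$ and $\Pf(B')$ around $B_0$. One finds that the linear equations of the tangent space restrict on $Z$ to $\Pf(C)$ and $\Pf(C')$, so
$$
\rho:\,G\,\dashrightarrow\,\PP(\ker B_0\oplus F^5),\qquad B\,\longmapsto\,\big(\Pf(C):\Pf(C')\big)~.
$$
For general $B$, the vector $\Pf(C)$ spans $\ker B\cap\ker B_0$. So both sides are fibred over $\PP(\ker B_0)$, and it suffices to show that $\rho$ is birational on the fibres over a general $v\in\ker B_0$. All coordinates of $v$ are non-zero.

Let $\Lambda$ be the six-dimensional space of skew matrices $C$ with $Cv=0$. On $\Lambda$ we have $\Pf(C)=\pf(C)\,v$ for a non-degenerate quadratic form $\pf$. The fibre of $G$ is the quadric $\pf=0$ in $\Lambda$. The map $B\mapsto[B-B_0]$ is the projection of this quadric from its smooth point $B_0$, hence it is birational onto $\PP(\Lambda)$. It remains to show that the six quadrics
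\begin{equation}\label{eq:six}
\pf(C),\quad \Pf_1(C'),\ \ldots,\ \Pf_5(C')
\end{equation}
define a birational map $\PP(\Lambda)\dashrightarrow\PP^5$.

These quadrics are linearly independent. Indeed, let $\epsilon_j$ be the $j$-th basis vector divided by $v_j$. At the point $(\epsilon_1-\epsilon_2)\wedge(\epsilon_3-\epsilon_4)$ of $\Lambda$ they all vanish except for $\Pf_5(C')$, by (\ref{eq:pf}). The same holds for the other indices, and $\pf\neq0$.

Next let
$$
\Pi\,=\,\{w\in F^5:\ \textstyle\sum v_jw_j=\sum e_jv_jw_j=0\}~.
$$
For $w\in\Pi$, the matrix $C(w)$ lies in $\Lambda$ and the quadrics (\ref{eq:six}) vanish on it. Any three of the $w_j$ are coordinates on $\Pi$, so the six products $w_jw_k$ with $j<k\leq4$ are a basis of the quadratic forms on $\Pi$. Hence $w\mapsto C(w)$ embeds $\PP(\Pi)$ as a Veronese surface in $\PP(\Lambda)$, and (\ref{eq:six}) is a basis of the quadrics containing it. In suitable coordinates, these quadrics map a symmetric $3\times3$ matrix to its adjugate. This map is birational.
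\end{proof}

\subsection{The torsors $V_r$}
Let $S=S_{\lambda,\mu}$ and let $F$ be an extension of $K$ in which $K$ is algebraically closed. Let $N$ be the norm of $M=F(\sqrt y)$ over $F$. For $r=(r_0,r_1)\in(F^*)^2$ we define a fourfold $V_r\subset S^\circ_F\times(R_{M/F}\GG_m)^2$ by
$$
x\,=\,r_0N(z_0),\qquad x-1\,=\,r_1N(z_1)~.
$$
It is a torsor over $S_F^\circ$ under $T_0=(R^1_{M/F}\GG_m)^2$, the square of the norm one torus. The case $\lambda=\mu$ of the next proposition goes back to \cite{CSS87}.

\begin{proposition}\label{prop:Vr}
If $V_r$ has an $F$-point, then $V_r\times\Aff^4$ is $F$-rational.
\end{proposition}

\begin{proof}
Let $m\in S^\circ(F)$ be the image of the point. The conic through $m$ has infinitely many $F$-points and they all lift to $V_r$. So we may assume that $m$ avoids any given finite subset of this conic.

\smallskip
\noindent\emph{The case $\lambda=\mu$.} Put $z_2=z_0z_1/(v+u\sqrt y)$ and $r_2=r_0r_1/b$. Then (\ref{eq:X}) becomes $x-\lambda=r_2N(z_2)$. Eliminating $x$ and homogenizing, we see that $V_r\times R_{M/F}\GG_m$ is birational to the common zero locus in $M^4=\Aff^8_F$ of the hermitian forms
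\begin{align*}
H_1&=r_0N(z_0)-r_1N(z_1)-N(z_3)~,\\
H_2&=r_0N(z_0)-r_2N(z_2)-\lambda N(z_3)~.
\end{align*}
(This locus is the inverse image of a plane under the flat map $(z_i)\mapsto(N(z_i))$, so the part where all $N(z_i)\neq0$ is dense in it.) It has an $F$-point $z^*$ with all $z_i^*\neq0$. For $\zeta\in M$,
$$
H_j(z+\zeta z^*)\,=\,H_j(z)+\mathrm{Tr}_{M/F}\big(\bar\zeta\,H_j(z,z^*)\big)~.
$$
The $M$-linear forms $H_1(\cdot,z^*)$ and $H_2(\cdot,z^*)$ are independent. So for general $z$ the two equations $H_j(z+\zeta z^*)=0$ have a unique solution $\zeta$. Thus the zero locus is birational to $M^4/Mz^*$, and already $V_r\times\Aff^2$ is $F$-rational.

\smallskip
\noindent\emph{The case $\lambda\neq\mu$.} Contracting the line $x=z=0$ on the cubic surface (\ref{eq:cubic}) gives a quartic del Pezzo surface $Y$ over $F$. We may assume that $m$ is not on any line of the cubic surface. For $i\in\{0,1,\infty,\lambda,\mu\}$, the components of the fibre over $i$ map to conics $C_i,\bar C_i$ on $Y_{\bar F}$ with $C_i+\bar C_i=-K_Y$. The classes
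$$
\delta_i\,:=\,\tfrac12(C_i-\bar C_i)\,\in\,\Pic(Y_{\bar F})\otimes\QQ
$$
have square $-1$ and they are orthogonal to each other and to $K_Y$. The sixteen lines, which generate $\Pic(Y_{\bar F})$, have the classes
$$
\ell_\varepsilon\,=\,-\tfrac14K_Y+\tfrac12\textstyle\sum_i\varepsilon_i\delta_i~,
$$
where $\varepsilon=(\varepsilon_0,\varepsilon_1,\varepsilon_\infty,\varepsilon_\lambda,\varepsilon_\mu)$ runs over the vectors of signs with a fixed product. The Galois group acts on the $\delta_i$ by sign changes, and it acts on $\delta_0,\delta_1,\delta_\infty$ through the same character, that of $M/F$.

On $Y$, the divisors of $x$ and $x-1$ are the norms of $C_0-C_\infty$ and $C_1-C_\infty$. The line bundles of these two divisors on $Y_M$, with their norms trivialized by $x/r_0$ and $(x-1)/r_1$, define a $T_0$-torsor $V\to Y$. It agrees with $V_r$ over the complement of the ten conics, so it is trivial at $m$. Its type identifies the character group of $T_0$ with
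$$
A\,=\,\langle\,\delta_0-\delta_\infty,\ \delta_1-\delta_\infty\,\rangle\,\subset\,\Pic(Y_{\bar F})~.
$$

We claim that $\Pic(Y_{\bar F})/A$ is a permutation module. The image of $\ell_\varepsilon$ in this quotient depends only on $s=\varepsilon_0+\varepsilon_1+\varepsilon_\infty$ and on $\varepsilon_\lambda,\varepsilon_\mu$. The lines with $s=\pm1$ thus give four elements, which are permuted by the Galois group. For signs $d,e,e'$ such that $\ell_{(d,d,d,e,e')}$ is a line, we have the relation
$$
\ell_{(d,d,d,e,e')}+\ell_{(d,-d,-d,-e,-e')}\,=\,\ell_{(d,d,-d,-e,e')}+\ell_{(d,-d,d,e,-e')}~.
$$
It shows that the four elements generate the quotient. As the quotient has rank four, they are a basis, which proves the claim.

Hence the N\'eron--Severi torus of $Y$ maps onto $T_0$, and the kernel is a quasi-trivial torus $R$ of dimension four. Let $\cT$ be the universal torsor which is trivial at $m$. The $T_0$-torsors $\cT/R$ and $V$ have the same type, so they differ by an element of $H^1(F,T_0)$. Both are trivial at $m$, so they are isomorphic. By Hilbert's Theorem 90, $\cT$ is birational to $V\times R$, and thus to $V_r\times\Aff^4$. Now apply Proposition \ref{prop:univ}.
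\end{proof}

\section{Stable rationality of the threefolds $X_{\lambda,\mu}$}

\subsection{The criterion}
Recall that $c_1,\ldots,c_n$ are the roots of $b$. We write $H^3_{nr}$ for unramified cohomology with coefficients in $\ZZ/2\ZZ$.

\begin{theorem}\label{thm:main}
Let $\lambda,\mu\in\CC\setminus\{0,1\}$ be distinct.
\begin{enumerate}
\item If $\lambda$ and $\mu$ are linked, then $X_{\lambda,\mu}\times\PP^8$ is rational.
\item Assume that the field $\QQ(\lambda,\mu,c_1,\ldots,c_n)$ has a discrete valuation $\nu$, of residue characteristic different from two, with the following properties:
\begin{enumerate}
\item[(i)] $\lambda$ and $\mu$ are integral, and their residues $\bar\lambda,\bar\mu$ are different from $0,1$ and are not linked,
\item[(ii)] some integer occurs an odd number of times in the list $\nu(c_1),\ldots,\nu(c_n)$.
\end{enumerate}
Then $H^3_{nr}(L(X_{\lambda,\mu})/L)\neq0$ for $L=\CC(E_\lambda)$. The smooth model $\cX_\mu$ has no integral Chow decomposition of the diagonal, and $X_{\lambda,\mu}$ is not stably rational.
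\end{enumerate}
\end{theorem}

\subsection{The proof of the main result}
The proof occupies the next three subsections. In all of them we consider the class
$$
\theta\,:=\,(y)\cup\gamma\,=\,(y,x,t-1)+(y,x-1,t)\,\in\,H^3(K(x,t))~.
$$
Here $x$ is the coordinate on $S=S_{\lambda,\mu}$. In \S\ref{sec:linked}, $t$ is the corresponding coordinate on $S_{\lambda,\lambda}$. In \S\ref{sec:unram} and \S\ref{sec:nonzero} it is the coordinate on $E_\lambda$.

\subsection{The linked case}\label{sec:linked}
Let $S'=S_{\lambda,\lambda}$ and put
$$
m_1\,=\,f_\lambda(x)f_\lambda(t),\qquad m_2\,=\,f_\mu(x)f_\lambda(t)~.
$$
Both $\lambda$ and $\mu$ are linked to $\lambda$. By Proposition \ref{prop:gamma} and \ref{sec:symbols}(b) there is an $h\in\CC(x,t)^*$ with $\gamma=(m_1,h)=(m_2,h)$. Since $(y)=(a)+(b)$, formula (\ref{eq:alpha}) gives
$$
\theta\,=\,(a,m_1,h)+(b,m_2,h)\,=\,\big(\alpha_{\lambda,\mu}(x)+\alpha_{\lambda,\lambda}(t)\big)\cup(h)~.
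$$
Therefore $\theta$ vanishes over $K(S\times S')$.

Let $P$ be the subvariety of $S^\circ\times S'^\circ\times(R_{K(\sqrt y)/K}\GG_m)^2$ defined by
$$
x\,=\,t\,N(z_0),\qquad x-1\,=\,(t-1)\,N(z_1)~.
$$
It is a torsor under a torus over $S^\circ\times S'^\circ$, so it is geometrically integral. Its generic fibre over $S'$ is the torsor $V_r$ of $S$, with $F=K(S')$ and $r=(t,t-1)$. By (\ref{eq:beta}) for $S'$ we have $(y,t)\neq0$ in $H^2(F)$. So Lemma \ref{lem:point} applies and $V_r$ has an $F$-point. By Proposition \ref{prop:Vr}, $P\times\Aff^4$ is $K$-birational to $S'\times\Aff^8$.

The class $\theta$ is symmetric in $x$ and $t$, and so are the equations of $P$ after inverting $z_0$ and $z_1$. The same argument, with $S$ and $S'$ interchanged, shows that $P\times\Aff^4$ is $K$-birational to $S\times\Aff^8$.

Hence $X_{\lambda,\mu}\times\Aff^8$ and $X_{\lambda,\lambda}\times\Aff^8$ have isomorphic function fields over $K$, and thus over $\CC$. The second variety is rational by Lemma \ref{lem:diag}. This proves part (1).

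\subsection{The class $\theta$ is unramified}\label{sec:unram}
Let $X=X_{\lambda,\mu}$ and $L=\CC\big(t,\sqrt{f_\lambda(t)}\big)$. Over $L(x)$, formula (\ref{eq:gamma}) gives $\gamma=(f_\lambda(x),h)$ for some $h$. Over $\CC(X)$ the class (\ref{eq:alpha}) vanishes, which means that $(y,f_\lambda(x))=(b,f_\lambda(x)f_\mu(x))$. So in $H^3(L(X))$ we have three expressions for $\theta$:
\begin{align*}
\theta\,&=\,\beta_0\cup(t-1)+\beta_1\cup(t)\\
&=\,(y,\,f_\lambda(x),\,h)\,=\,(b,\,f_\lambda(x)f_\mu(x),\,h)~.
\end{align*}

Consider a discrete valuation of $L(X)$ which is trivial on $L$. If it is trivial on $K$, then the first expression is unramified, because $\beta_0,\beta_1\in\Br(S)$ and $S$ is proper over $K$.

Otherwise the completion of $L(X)$ contains the completion of $K$ at a point $y_0\in\PP^1(\CC)$. If $y_0\neq0,\infty$ then $y$ is a square in this field. If $y_0$ is $0$ or $\infty$ then $b$ is a square in it, since $b(0)\neq0$ and $n$ is even. In either case $\theta$ vanishes over the completion. Thus $\theta\in H^3_{nr}(L(X)/L)$.

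\subsection{The class $\theta$ is non-zero}\label{sec:nonzero}
Let $\nu$ be as in part (2) and suppose that $\theta=0$ in $H^3(L(X))$. Then $\theta$ already vanishes over $k(X\times E_\lambda)$, for a finitely generated extension $k$ of $\QQ(\lambda,\mu,c_1,\ldots,c_n)$. Extend $\nu$ to a discrete valuation of $k$. After enlarging $k$ and renormalizing $\nu$, we may assume that $k$ is complete, with uniformizer $\pi$ and algebraically closed residue field $\kappa$, and that all $\nu(c_j)$ are divisible by four. By (ii) there is an integer $e\equiv2\bmod4$ such that the number of $j$ with $\nu(c_j)>e$ is odd.

Put $y=\pi^e\eta$ and give $k(\eta,x,t)$ the Gauss valuation. By (i), it extends to
$$
k\big(\eta,x,t,\sqrt{f_\mu(x)},\sqrt{f_\lambda(t)}\big)
$$
with residue field $\kappa(E_{\bar\mu}\times E_{\bar\lambda})(\eta)$. Let $\Omega$ be the completion.

In $\Omega$, the element $y-c_j$ is a square if $\nu(c_j)<e$, and it is $y$ times a square if $\nu(c_j)>e$. Therefore $a=yb$ is a square in $\Omega$. So are $-1$ and $f_\mu(x)$. It follows that the conic
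$$
b\,(x-\lambda)v^2-a\,(x-\mu)u^2\,=\,x(x-1)
$$
has an $\Omega$-point with $v=0$. Its function field over $\Omega$ is then a purely transcendental extension of $\Omega$, and it contains $k(X\times E_\lambda)$. Hence $\theta=0$ in $H^3(\Omega)$.

As $e$ is even, $\theta=(\eta,x,t-1)+(\eta,x-1,t)$, and all entries are units. The cohomology of the residue field of $\Omega$ injects into that of $\Omega$. So $(\eta)\cup\gamma$ vanishes over $\kappa(E_{\bar\mu}\times E_{\bar\lambda})(\eta)$. Taking the residue at $\eta=0$, we find that $\gamma$ vanishes over $\kappa(E_{\bar\mu}\times E_{\bar\lambda})$. By Proposition \ref{prop:gamma}, $\bar\lambda$ and $\bar\mu$ are linked, which contradicts (i).

Thus $H^3_{nr}(L(X)/L)\neq0$, whereas $H^3(L)=0$. For a smooth projective variety with an integral Chow decomposition of the diagonal these two groups are equal (\cite[Theorem 2.11]{Mer08}), and every smooth projective stably rational variety has such a decomposition. This proves part (2).
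\qed

\section{The locus of stably rational fibres}

\subsection{A family defined over $\QQ$}
We now apply Theorem \ref{thm:main} to the families $\cX\to U$ of Proposition \ref{prop:family}.

\begin{corollary}\label{cor:Q}
Let $\cX\to\CC\setminus\{0,1,-1\}$ be the smooth projective family whose fibre $\cX_\mu$ is birational to the threefold
$$
(y-1)(y-3)\big((x+1)v^2-(x-\mu)\,y\,u^2\big)\,=\,x(x-1)~.
$$
The set of all $\mu$ for which $\cX_\mu$ is stably rational is dense in the Euclidean topology, and it consists of algebraic numbers.
\end{corollary}

\begin{proof}
Density follows from Theorem \ref{thm:main}(1) and Lemma \ref{lem:dense}. If $\mu$ is transcendental, let $\nu$ be the Gauss extension to $\QQ(\mu)$ of the $3$-adic valuation. Then $\bar\mu$ is transcendental over $\FF_3$, so $E_{\bar\mu}$ is not isogenous to the curve $E_{-1}$, which is defined over $\FF_3$. The roots of $b$ have valuations $0$ and $1$. Hence Theorem \ref{thm:main}(2) applies.
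\end{proof}

\subsection{A family in which every fibre is decided}
Fix $\lambda\in\CC\setminus\{0,1\}$, choose $s_1,s_2\in\CC$ algebraically independent over $\QQ(\lambda)$, and let
$$
b\,=\,(y-1)(y-s_1)(y-s_2)(y-s_1^2s_2^2)~.
$$

\begin{corollary}\label{cor:exact}
For this $b$ and every $\mu\in\CC\setminus\{0,1,\lambda\}$, the following are equivalent:
\begin{enumerate}
\item $\cX_\mu$ is stably rational,
\item $\cX_\mu$ has an integral Chow decomposition of the diagonal,
\item $\lambda$ and $\mu$ are linked,
\item the Brauer class $\gamma$ vanishes on the Kummer surface of $E_\lambda\times E_\mu$.
\end{enumerate}
\end{corollary}

\begin{proof}
Conditions (3) and (4) are equivalent by Proposition \ref{prop:gamma}. Condition (3) implies (1) by Theorem \ref{thm:main}(1), and (1) implies (2).

Assume that $\lambda$ and $\mu$ are not linked. At least one of $s_1,s_2$ is transcendental over $\QQ(\lambda,\mu)$. So $\QQ(\lambda,\mu,s_1,s_2)$ has a discrete valuation $\nu$ which is trivial on $\QQ(\lambda,\mu)$ and for which $n_1=\nu(s_1)$ and $n_2=\nu(s_2)$ are not both zero. It satisfies (i). The roots of $b$ have the valuations $0$, $n_1$, $n_2$, $2n_1+2n_2$. Each of the three ways of grouping these into two pairs of equal numbers forces $n_1=n_2=0$. So (ii) holds, and (2) fails by Theorem \ref{thm:main}(2).
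\end{proof}

\subsection{Remark}
By Proposition \ref{prop:family}, all fibres in either of these families have the same principally polarized intermediate Jacobian. So even within one connected family of rationally connected threefolds, the integral Hodge structure determines neither stable rationality nor the existence of a decomposition of the diagonal. Our arguments do not decide whether the stably rational fibres are rational, and they do not settle the density question for smooth cubic threefolds.

\begin{thebibliography}{BCSS85}

\bibitem[Ara75]{Ara75} J.~Kr.~Arason, \emph{Cohomologische Invarianten quadratischer Formen}, J. Algebra \textbf{36} (1975), 448--491.

\bibitem[Bea77]{Bea77} A.~Beauville, \emph{Vari\'et\'es de Prym et jacobiennes interm\'ediaires}, Ann. Sci. \'Ecole Norm. Sup. \textbf{10} (1977), 309--391.

\bibitem[BCSS85]{BCSS85} A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, P.~Swinnerton-Dyer, \emph{Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. \textbf{121} (1985), 283--318.

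\bibitem[Bel85]{Bel85} M.~Beltrametti, \emph{On the Chow group and the intermediate Jacobian of a conic bundle}, Ann. Mat. Pura Appl. \textbf{141} (1985), 331--351.

\bibitem[BO20]{BO20} O.~Benoist, J.~C.~Ottem, \emph{Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero}, Comment. Math. Helv. \textbf{95} (2020), 27--35.

\bibitem[Blo81]{Blo81} S.~Bloch, \emph{On the Chow groups of certain rational surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{14} (1981), 41--59.

\bibitem[CMR04]{CMR04} C.~Ciliberto, M.~Mella, F.~Russo, \emph{Varieties with one apparent double point}, J. Algebraic Geom. \textbf{13} (2004), 475--512.

\bibitem[CT19]{CT19} J.-L.~Colliot-Th\'el\`ene, \emph{Cohomologie non ramifi\'ee dans le produit avec une courbe elliptique}, Manuscripta Math. \textbf{160} (2019), 561--565.

\bibitem[CTC79]{CTC79} J.-L.~Colliot-Th\'el\`ene, D.~Coray, \emph{L'\'equivalence rationnelle sur les points ferm\'es des surfaces rationnelles fibr\'ees en coniques}, Compositio Math. \textbf{39} (1979), 301--332.

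\bibitem[CTS87]{CTS87} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, \emph{La descente sur les vari\'et\'es rationnelles, II}, Duke Math. J. \textbf{54} (1987), 375--492.

\bibitem[CSS87]{CSS87} J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, P.~Swinnerton-Dyer, \emph{Intersections of two quadrics and Ch\^atelet surfaces, I, II}, J. Reine Angew. Math. \textbf{373} (1987), 37--107; \textbf{374} (1987), 72--168.

\bibitem[EGS25]{EGS25} P.~Engel, O.~de Gaay Fortman, S.~Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[GvG23]{GvG23} F.~Galluzzi, B.~van Geemen, \emph{Invariants of vanishing Brauer classes}, arXiv preprint (2023).

\bibitem[HKT23]{HKT23} B.~Hassett, A.~Kresch, Yu.~Tschinkel, \emph{Stable rationality in smooth families of threefolds}, Duke Math. J. \textbf{172} (2023), 1145--1172.

\bibitem[HPT18]{HPT18} B.~Hassett, A.~Pirutka, Yu.~Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. \textbf{220} (2018), 341--365.

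\bibitem[Lam05]{Lam05} T.~Y.~Lam, \emph{Introduction to quadratic forms over fields}, Grad. Stud. Math. \textbf{67}, Amer. Math. Soc., 2005.

\bibitem[Mer08]{Mer08} A.~Merkurjev, \emph{Unramified elements in cycle modules}, J. London Math. Soc. \textbf{78} (2008), 51--64.

\bibitem[NS19]{NS19} J.~Nicaise, E.~Shinder, \emph{The motivic nearby fiber and degeneration of stable rationality}, Invent. Math. \textbf{217} (2019), 377--413.

\bibitem[Sch19]{Sch19} S.~Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. \textbf{32} (2019), 1171--1199.

\bibitem[SS07]{SS07} V.~Serganova, A.~Skorobogatov, \emph{Del Pezzo surfaces and representation theory}, Algebra Number Theory \textbf{1} (2007), 393--419.

\bibitem[SZ12]{SZ12} A.~Skorobogatov, Yu.~Zarhin, \emph{The Brauer group of Kummer surfaces and torsion of elliptic curves}, J. Reine Angew. Math. \textbf{666} (2012), 115--140.

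\bibitem[SV10]{SV10} B.~Sturmfels, M.~Velasco, \emph{Blow-ups of $\PP^{n-3}$ at $n$ points and spinor varieties}, J. Commut. Algebra \textbf{2} (2010), 223--244.

\bibitem[TZ26]{TZ26} Yu.~Tschinkel, Z.~Zhang, \emph{Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

\bibitem[Voi17]{Voi17} C.~Voisin, \emph{On the universal $\mathrm{CH}_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. \textbf{19} (2017), 1619--1653.

\end{thebibliography}

\end{document}
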